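\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newcommand{\IF}{{\mathbb F}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\cali}{{\mathcal I}}
\newcommand{\calk}{{\mathcal K}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\RG}{\operatorname{RG}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\ab}{\mathrm{ab}}

\title[The limits of approximation in prime characteristic]
{The first $L^2$-Betti number and the limits of approximation in prime characteristic}
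\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{First $L^2$-Betti number, mod $p$ homology growth, rank gradient, torsion growth}
\subjclass[2020]{Primary: 20F65; Secondary: 20E18, 20J05}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group and $(G_i)$ a descending chain of normal
subgroups of $p$-power index with trivial intersection. Ershov and L\"uck proved that
$b_1^{(2)}(G)\le\lim_{i}b_1(G_i;\IF_p)/[G:G_i]$. We show that equality holds whenever
the chain defines the pro-$p$ topology of $G$. We also show that it fails in general:
for every prime $p$ there are a free-by-cyclic group $F_n\rtimes\IZ$ and such a chain
for which the limit is positive. Consequently, for finitely presented groups, mod $p$
homology growth and rank gradient can depend on the chain, rank gradient can exceed the
first $L^2$-Betti number, and the torsion in first homology can grow exponentially.
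\end{abstract}

\maketitle

\section{Introduction}

\subsection{$\IQ$-approximation and $\IF_p$-approximation}
Let $G$ be a finitely generated group and $p$ a prime. We write $b_1(G;K)$ for the
dimension of $H_1(G;K)$ over a field $K$, abbreviate $b_1(G;\IQ)$ to $b_1(G)$, and write
$b_1^{(2)}(G)$ for the first $L^2$-Betti number. The minimal number of generators is
denoted by $d(G)$; for pro-$p$ groups we count topological generators.

A \emph{chain} in $G$ is a sequence $G=G_0\supseteq G_1\supseteq\cdots$ of normal
subgroups of finite index. It is \emph{residual} if $\bigcap_iG_i=\{1\}$, and it is a
\emph{$p$-chain} if all indices are powers of $p$. A $p$-chain is \emph{cofinal} if every
normal subgroup of $p$-power index contains one of its terms. In characteristic zero the
growth of homology along residual chains is described by the following theorem
(see \cite{L94} and \cite[Theorem~13.3]{L02}).

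\begin{theorem}[L\"uck]\label{thm:Lueck}
Let $(G_i)$ be a residual chain in $G$ and $X$ a free $G$-$CW$-complex with finitely many
orbits of cells. Then $b_1(G_i\backslash X)/[G:G_i]$ converges to
$b_1^{(2)}(X;\caln(G))$. In particular, $b_1(G_i)/[G:G_i]$ converges to $b_1^{(2)}(G)$ if
$G$ is finitely presented.
\end{theorem}

In characteristic $p$ there is a general inequality \cite[Theorem~1.6]{EL}.

\begin{theorem}[Ershov--L\"uck]\label{thm:EL}
For a residual $p$-chain $(G_i)$ in a finitely generated group $G$, the numbers
$b_1(G_i;\IF_p)/[G:G_i]$ are non-increasing, and
\begin{equation}\label{eq:EL}
b_1^{(2)}(G)\le\lim_{i\to\infty}\frac{b_1(G_i;\IF_p)}{[G:G_i]}.
\end{equation}
\end{theorem}

We prove that \eqref{eq:EL} is an equality for all cofinal chains, and that it can be
strict for other chains, even if $G$ is finitely presented.

\subsection{Equality for cofinal chains}
Our first result complements \eqref{eq:EL} by a lower bound for $b_1^{(2)}(G)$. The two
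bounds coincide when the chain is cofinal.

\begin{theorem}\label{thm:equality}
Let $(G_i)$ be a residual $p$-chain in a finitely generated group $G$, and let $P_i$ be
the closure of $G_i$ in the pro-$p$ group $P=\varprojlim G/G_i$. Then
\[
\lim_{i\to\infty}\frac{d(P_i)}{[G:G_i]}\le b_1^{(2)}(G).
\]
If $(G_i)$ is cofinal, then
\[
b_1^{(2)}(G)=\lim_{i\to\infty}\frac{b_1(G_i;\IF_p)}{[G:G_i]}.
\]
\end{theorem}

Thus for every finitely generated residually-$p$ group, $b_1^{(2)}(G)$ is the minimum of
the right side of \eqref{eq:EL} over all residual $p$-chains. In particular it is
determined by the pro-$p$ completion of $G$. There is also a version for residually
finite groups.

\begin{theorem}\label{thm:refinement}
Let $(\Phi_i)$ be a residual chain in a finitely generated group $G$. Then there is a
chain $(G_i)$ with $G_i\subseteq\Phi_i$ and
\[
\limsup_{i\to\infty}\frac{b_1(G_i;\IF_p)}{[G:G_i]}\le b_1^{(2)}(G).
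\]
If $G$ is finitely presented, the sequence converges to $b_1^{(2)}(G)$.
\end{theorem}

Two earlier results point towards Theorem~\ref{thm:equality}. Jaikin-Zapirain
\cite{JZ} proved its first assertion when $P$ is a free pro-$p$ group. Lackenby
\cite{La10} proved that a finitely presented group is large if the right side of
\eqref{eq:EL} is positive for its derived $p$-series. The theorem is special to degree
one: Avramidi, Okun and Schreve \cite{AOS} found right-angled Artin groups whose mod $p$
and rational homology growth differ in higher degrees along every residual chain.

\subsection{Dependence on the chain}
Ershov and L\"uck asked for which finitely presented groups and residual chains the
normalized Betti numbers over $\IQ$ and $\IF_p$ have the same limit, and whether the
limit over $\IF_p$ is independent of the chain \cite[Questions~1.5, 1.14 and~1.15]{EL}.
Independence is known for amenable groups \cite{LLS}, for right-angled Artin groups
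\cite{AOS} and for related groups such as Bestvina--Brady groups \cite{FHL}. Our second
result shows that it fails in general. In particular, cofinality cannot be omitted from
Theorem~\ref{thm:equality}.

\begin{theorem}\label{thm:counterexample}
For every prime $p$ there are a group $G=F_n\rtimes\IZ$, with $F_n$ free of finite rank,
and a residual $p$-chain $(G_i)$ in $G$ such that
\[
\lim_{i\to\infty}\frac{b_1(G_i;\IF_p)}{[G:G_i]}>0.
\]
On the other hand $b_1^{(2)}(G)=0$, and $d(G_i')/[G:G_i']\to0$ for every cofinal
$p$-chain $(G_i')$ in $G$.
\end{theorem}

\subsection{Connection with rank gradient and torsion growth}
The \emph{rank gradient} of a chain is
$\RG(G;(G_i))=\lim_i(d(G_i)-1)/[G:G_i]$. It was asked in \cite[Question~1.10]{EL}
whether it equals $b_1^{(2)}(G)$ for all residual chains in infinite groups. Its
independence of the residual chain is recorded as open in \cite{DS}. The existence of a
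finitely presented group with exponential torsion growth in first homology along a
residual chain is recorded as open in \cite[Question~1]{Ru}.
Theorem~\ref{thm:counterexample} settles all three questions.

\begin{corollary}\label{cor:consequences}
For $G$, $(G_i)$ and $(G_i')$ as in Theorem~\ref{thm:counterexample} we have
\begin{enumerate}
\item $\RG(G;(G_i))>0=b_1^{(2)}(G)=\RG(G;(G_i'))$;
\item $\displaystyle\liminf_{i\to\infty}\frac{\log|\tors H_1(G_i;\IZ)|}{[G:G_i]}>0$.
\end{enumerate}
\end{corollary}

Indeed, (1) holds because $d(G_i)\ge b_1(G_i;\IF_p)$. The torsion group in (2) has order
at least $p^{\,b_1(G_i;\IF_p)-b_1(G_i)}$, and $b_1(G_i)/[G:G_i]\to0$ by
Theorem~\ref{thm:Lueck}.

By (1) and \cite[Theorem~1]{AN}, the actions of $G$ on $\varprojlim G/G_i$ and
$\varprojlim G/G_i'$ have different costs, so $G$ does not have fixed price. The first
example of a group without fixed price was given in a recent preprint of OpenAI
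\cite{OAI}. There the expensive action is a Bernoulli shift, which gives no lower bound
for rank gradient or homology growth. We borrow from \cite{OAI} the idea of using an
amalgam $\Lambda*_J(J\times\IZ)$ together with a height function, but none of its
results. We do not decide whether the infimum of the rank gradient over all residual
chains can exceed $b_1^{(2)}(G)$.

Theorems~\ref{thm:equality} and~\ref{thm:refinement} are proved in
Section~\ref{sec:equality}. Section~\ref{sec:functions} constructs large spaces of
functions on certain finite $p$-groups, and Section~\ref{sec:counterexample} turns them
into cohomology classes to prove Theorem~\ref{thm:counterexample}.

\section{The first $L^2$-Betti number and the rank of open subgroups}
\label{sec:equality}

We deduce Theorems~\ref{thm:equality} and~\ref{thm:refinement} from the following
statement.

\begin{theorem}\label{thm:pro-p}
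Let $Y$ be a finite connected $CW$-complex and $\pi_1(Y)\to P$ a homomorphism with dense
image in a pro-$p$ group. Let $(P_i)$ be a descending sequence of open normal subgroups
with trivial intersection, and let $Y_i\to Y$ be the corresponding coverings. Then
\[
\lim_{i\to\infty}\frac{d(P_i)}{[P:P_i]}\le\liminf_{i\to\infty}\frac{b_1(Y_i)}{[P:P_i]}.
\]
\end{theorem}

The issue is the torsion in the abelianizations $P_i^{\ab}$. We show that cyclic
summands of small order force a drop in the normalized rank further down the sequence,
so there are few of them. Summands of large order are then controlled by a determinant
estimate.

Let $A$ be a finite group, $Z$ a matrix over $K[A]$ and $W\ne0$ a finite-dimensional
$K[A]$-module. Write $\rk_W(Z)$ for the rank of the $K$-linear map that $Z$ induces on
columns with entries in $W$, divided by $\dim_KW$. The next lemma is a standard variant
of \cite[Lemma~2.2]{EL}.

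\begin{lemma}\label{lem:rank}
If $A$ is a $p$-group and $K$ has characteristic $p$, then
$\rk_{K[A]}(Z)\ge\rk_W(Z)$.
\end{lemma}

\begin{proof}
The module $K[A]\otimes_KW$ with the diagonal action is free, so it gives the same
normalized rank as $K[A]$. It also has a filtration whose $|A|$ quotients are isomorphic
to $W$, because all composition factors of $K[A]$ are trivial. The rank of a block
triangular matrix is at least the sum of the ranks of its diagonal blocks.
\end{proof}

We also need a special case of a theorem of Wiebe \cite{Wi}.

\begin{lemma}\label{lem:Wiebe}
Let $Z$ be an $s\times s$ matrix over $\IF_p[[t_1,\dots,t_s]]$ with
$\sum_jZ_{ij}t_j=t_i^{q_i}$ for all $i$, where $q_i\ge1$. Then the monomial
$\prod_it_i^{q_i-1}$ has coefficient $1$ in $\det Z$.
\end{lemma}

\begin{proof}
Let $I=(t_1^{q_1},\dots,t_s^{q_s})$. Take $s-1$ rows $z$, each satisfying
$\sum_jz_jt_j\in I$, and let $\mu_j$ be the determinant obtained by adding the standard
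row $e_j$. Cramer's rule gives $t_j\mu_l\equiv t_l\mu_j$ modulo $I$. So adding the row
$t_je_l-t_le_j$ instead gives a determinant in $I$.

The $i$-th row of $Z$ differs from $t_i^{q_i-1}e_i$ by a linear relation among
$t_1,\dots,t_s$, and all such relations are combinations of the rows $t_je_l-t_le_j$.
Replacing one row at a time, we get $\det Z\equiv\prod_it_i^{q_i-1}$ modulo $I$. This
monomial occurs in no element of $I$.
\end{proof}

\begin{proposition}\label{prop:drop}
Let $P$ be a finitely generated pro-$p$ group with
$P^{\ab}\cong\prod_{i=1}^s\IZ/q_i\times\IZ_p^{d-s}$, where all $q_i>1$. Then $P$ has an
open normal subgroup $N$ with
\[
\frac{d(N)}{[P:N]}\le d(P)-\sum_{i=1}^s\frac1{q_i}.
\]
\end{proposition}

\begin{proof}
We may assume $s\ge1$. Note that $d=d(P)$. Let $F$ be the free pro-$p$ group on
$x_1,\dots,x_d$, and map it onto $P$ by sending the $x_i$ to lifts of generators of the
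given factors of $P^{\ab}$. For $i\le s$ the kernel contains an element
$r_i\in x_i^{q_i}\overline{[F,F]}$. Let $N$ be the kernel of the projection from $P$ to
$A=\prod_{i\le s}\IZ/q_i$.

Map $\IF_p[[F]]$ to $\IF_p[[t_1,\dots,t_s]]$ by $x_j\mapsto1+t_j$ for $j\le s$ and
$x_j\mapsto1$ for $j>s$. Let $Z$ be the image of the matrix of Fox derivatives
$(\partial r_i/\partial x_j)_{i,j\le s}$. The identity
$r_i-1=\sum_j(\partial r_i/\partial x_j)(x_j-1)$ becomes $\sum_jZ_{ij}t_j=t_i^{q_i}$.

Put $m=\max q_i$, let $K=\IF_p(v_1,\dots,v_s)$ be a rational function field, and
substitute $t_i=v_iz^{m/q_i}$. Distinct monomials in the $t_i$ give distinct monomials in
the $v_i$. So by Lemma~\ref{lem:Wiebe} the series $\det Z\in K[[z]]$ vanishes to order
at most
\[
\sum_i(q_i-1)\frac m{q_i}=m\Bigl(s-\sum_i\frac1{q_i}\Bigr).
\]
This number bounds the $K$-dimension of the cokernel of $Z$ over $K[[z]]$, and hence over
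$W=K[[z]]/(z^m)$. The substitution makes $W$ a module over
$K[A]=K[t_1,\dots,t_s]/(t_i^{q_i})$, and we have shown $\rk_W(Z)\ge\sum_i1/q_i$. By
Lemma~\ref{lem:rank}, $\rk_{\IF_p[A]}(Z)\ge\sum_i1/q_i$.

Shapiro's lemma gives $d(N)=\dim H^1(P;\IF_p[A])$. A continuous cocycle is determined by
its values on $x_1,\dots,x_d$, and these values are annihilated by the $s\times d$ matrix
$(\partial r_i/\partial x_j)$, which contains $Z$ as a submatrix. Hence
$d(N)\le|A|\,(d-\sum_i1/q_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pro-p}]
Put $n_i=[P:P_i]$, and let $\beta$ be the infimum of $d(U)/[P:U]$ over the open subgroups
$U$ of $P$. Every such $U$ contains some $P_i$. So by Schreier's formula $d(P_i)/n_i$
decreases to $\beta$.

Fix $j\ge1$. Let $s_i$ be the number of non-trivial cyclic factors of order at most $p^j$
in $P_i^{\ab}$. Proposition~\ref{prop:drop} for $P_i$ gives
$\beta\le(d(P_i)-s_ip^{-j})/n_i$. Therefore $s_i/n_i\to0$.

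The order of $\tors H_1(Y_i;\IZ)$ divides a non-zero minor of the second cellular
boundary matrix of $Y_i$. This matrix has $O(n_i)$ columns, of uniformly bounded length.
By Hadamard's inequality $|\tors H_1(Y_i;\IZ)|\le p^{Cn_i}$, with $C$ depending only on
$Y$. Since $H_1(Y_i;\IZ)$ maps onto $P_i^{\ab}/p^jP_i^{\ab}$, we obtain
\[
j\,(d(P_i)-s_i)\le\log_p|P_i^{\ab}/p^jP_i^{\ab}|\le j\,b_1(Y_i)+Cn_i.
\]
Dividing by $jn_i$ gives $\beta\le\liminf_ib_1(Y_i)/n_i+C/j$. Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
Choose a presentation of $G$ with finitely many generators and relators
$r_1,r_2,\dots$. Let $X_k$ be the part of its Cayley complex that consists of the
$1$-skeleton and the $2$-cells belonging to $r_1,\dots,r_k$. The dimension over $\caln(G)$
is additive and commutes with directed unions \cite[Theorem~6.7]{L02}. Applying this to
the images of the second boundary maps, as in \cite[Section~2]{EL}, gives
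\begin{equation}\label{eq:exhaust}
\lim_{k\to\infty}b_1^{(2)}(X_k;\caln(G))=b_1^{(2)}(G).
\end{equation}
By Theorem~\ref{thm:pro-p} for $Y=G\backslash X_k$ and by Theorem~\ref{thm:Lueck},
\[
\lim_{i\to\infty}\frac{d(P_i)}{[G:G_i]}\le
\lim_{i\to\infty}\frac{b_1(G_i\backslash X_k)}{[G:G_i]}=b_1^{(2)}(X_k;\caln(G))
\]
for every $k$. The first assertion follows from \eqref{eq:exhaust}. If the chain is
cofinal, then $[G_i,G_i]G_i^p$ contains one of its terms, so $d(P_i)=b_1(G_i;\IF_p)$. The
second assertion now follows from Theorem~\ref{thm:EL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refinement}]
For a group $H$ put $D_0(H)=H$ and $D_{l+1}(H)=[D_l(H),D_l(H)]D_l(H)^p$. Let $G_0=G$.
Given $G_{i-1}$, let $H=G_{i-1}\cap\Phi_i$. Apply Theorem~\ref{thm:pro-p} to
$Y=H\backslash X_k$, the pro-$p$ completion of $H$ and the closures of the $D_l(H)$. It
shows that for large $l$ the normal subgroup $G_i=D_l(H)$ of $G$ satisfies
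\[
\frac{b_1(G_i;\IF_p)}{[G:G_i]}\le\frac{b_1(G_i\backslash X_k)}{[G:G_i]}+\frac1i
\qquad\text{for all }k\le i.
\]
The resulting chain is residual, so Theorem~\ref{thm:Lueck} and \eqref{eq:exhaust} give
the stated inequality. If $G$ is finitely presented, the matching lower bound comes from
$b_1(G_i;\IF_p)\ge b_1(G_i)$ and Theorem~\ref{thm:Lueck}.
\end{proof}

\section{Functions of low degree on finite $p$-groups}
\label{sec:functions}

From now on $q\ge110$ is a power of $p$, and
\[
Q=q^8,\qquad\IF=\IF_Q,\qquad\delta=\frac Q{q-1},\qquad[i]=\frac{q^i-1}{q-1}.
\]
Note that $[i]+q^i[j]=[i+j]$, that $[i]\le\delta$ for $i\le8$, and that
$108\,\delta\le Q-3$.

For a matrix $X$, let $X^{(q)}$ be obtained by raising all entries to the $q$-th power.
For a commutative $\IF$-algebra $R$, consider the ring of series
$\sum_{i\ge0}X_i\tau^i$ with $X_i\in M_3(R)$ and the rule $\tau X=X^{(q)}\tau$. It has
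endomorphisms $\sigma$ and $\rho_s$, for $s\in R$, given by
\[
\sigma\Bigl(\sum X_i\tau^i\Bigr)=\sum X_i^{(Q)}\tau^i,\qquad
\rho_s\Bigl(\sum X_i\tau^i\Bigr)=\sum s^{[i]}X_i\tau^i.
\]
Let $U(R)$ be the group of series with $X_0=1$, and $U_N(R)$ its reduction modulo
$\tau^{N+1}$. Then $U_N(\IF)$ is a finite $p$-group on which $\sigma$ acts trivially.
Call $\gamma\in U(\IF)$ \emph{short} if both $\gamma$ and $\gamma^{-1}$ are polynomials
in $\tau$ of degree at most $2$.

\begin{theorem}\label{thm:functions}
For every $N\ge4$ there is an $\IF$-vector space $W_N$ of functions
$U_N(\IF)\to\IF$, of dimension $Q^{-36}|U_N(\IF)|$, with the following property. If
$f\in W_N$, $g\in U(\IF)$ and $\gamma$ is short, then the function
$s\mapsto f(g\rho_s(\gamma))$ on $\IF$ is given by a polynomial of degree at most $Q-3$.
\end{theorem}

The point is that the proportion $Q^{-36}$ does not depend on $N$. The functions will be
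the periodic points of a Cartier operator on a tower of Lang coverings. Their dimension
is computed by the mechanism behind the Deuring--Shafarevich formula (compare \cite{Cr}).
The tower is a matrix analogue of the Drinfeld modular towers in \cite{El}, and the
curves $s\mapsto g\rho_s(\gamma)$ play the role of Moret-Bailly's rational curves in
supersingular loci \cite{MB}. No result from these papers is needed.

\subsection{Preliminaries}
Fix $N\ge4$. Let $V_N(R)$ be the set of $x=1+\sum_{i=1}^Nx_i\tau^i$ in $U_N(R)$ such that
$\sigma(x)^{-1}x$ has no terms $\tau^i$ with $4<i\le N$. This defines an affine scheme
over $\IF$ with $V_N(\IF)=U_N(\IF)$. Let $R_N$ be its coordinate ring. In particular
$R_4=\IF[h_1,\dots,h_{36}]$, where the $h_\nu$ are the entries of $x_1,\dots,x_4$.

The first four coefficients $A_1,\dots,A_4$ of $\sigma(x)^{-1}x-1$ have entries in $R_4$,
and the equations defining $V_N$ are
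\[
x_i-x_i^{(Q)}=\sum_{l=1}^4x_{i-l}^{(Q)}A_l^{(q^{i-l})}\qquad(4<i\le N).
\]
Hence $R_N$ arises from $R_4$ by successively adjoining roots of equations $y^Q-y=c$, and
it is finite \'etale over $R_4$. The $p$-group $H=\ker(U_N(\IF)\to U_4(\IF))$, of order
$Q^{-36}|U_N(\IF)|$, acts on $V_N$ by left multiplication. Two geometric points $x,x'$
over the same point of $V_4$ satisfy $\sigma(x'x^{-1})=x'x^{-1}$, so $H$ acts simply
transitively on geometric fibres. Thus $R_N$ is an $H$-Galois extension of $R_4$. It
follows that $R_N^H=R_4$ and that $R_N$ is projective over $R_4[H]$, and therefore over
$\IF[H]$.

Since $R_N$ is \'etale over $\IF[h_1,\dots,h_{36}]$, every $f\in R_N$ has a unique
expression
\begin{equation}\label{eq:basis}
f=\sum_{e\in\{0,\dots,Q-1\}^{36}}h^ef_e^{\,Q},\qquad f_e\in R_N.
\end{equation}
Put $\psi(f)=f_0$. The operator $\psi$ is $\IF$-linear and commutes with $H$. Let $W_N$
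be the space of those $f\in R_N$ with $\psi^l(f)=f$ for some $l\ge1$.

\begin{lemma}\label{lem:periodic}
We have $\dim_\IF W_N=|H|$, and an element of $W_N$ is determined by its values on
$U_N(\IF)$.
\end{lemma}

\begin{proof}
On $R_4$ the operator $\psi$ sends $h^e$ to $h^{e/Q}$ if $Q$ divides $e$, and to $0$
otherwise. So for $f\in R_4$ the iterates $\psi^l(f)$ are eventually equal to the
constant term of $f$. In particular $W_N^H=\IF$.

Next, every $f\in R_N$ is killed by a non-zero polynomial in $\psi$. To see this, let $I$
be the nilpotent augmentation ideal of $\IF[H]$, and use induction on the least $j$ with
$I^jf=0$. By induction some non-zero polynomial $\chi(\psi)$ kills $(u-1)f$ for all
$u\in H$. Then $\chi(\psi)f$ lies in $R_4$, where the claim is clear.

By primary decomposition, $R_N$ is the direct sum of the subspace on which $\psi$ is
locally nilpotent and the subspace of elements killed by a polynomial with non-zero
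constant term. The latter is $W_N$, because $\IF$ is finite. So $W_N$ is projective over
the local ring $\IF[H]$, hence free, and it has rank one because $W_N^H=\IF$.

The kernel of evaluation on $U_N(\IF)$ is an $\IF[H]$-submodule of $W_N$ containing no
non-zero constant. It thus has no non-zero invariants, and must be zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:functions}}
Fix $g\in U(\IF)$ and a short $\gamma$. Let $t$ be an indeterminate and
$x=g\rho_t(\gamma)\in U(\IF[t])$. Then
\[
A^0=\sigma(x)^{-1}x=\rho_{t^Q}(\gamma^{-1})\rho_t(\gamma)
\]
has degree at most $4$ in $\tau$, so $x$ defines a point of $V_N(\IF[t])$. By
Lemma~\ref{lem:periodic} it remains to bound the degree of $f(x)\in\IF[t]$ for
$f\in W_N$. We shall lift a polydisc centred at $x$ from $V_4$ to $V_N$ and then prove a
Cauchy estimate on it.

Let $K$ be the perfect closure of $\IF(t)$. Fix $T>1$ and give $K$ the absolute value
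with $|c|=T^{\deg c}$ for $0\ne c\in\IF[t]$. Put $\eta=T^{-2\delta}$. Let $\calb$ be the
ring of series in $K[[\xi_1,\dots,\xi_{36}]]$ for which
\[
\Bigl\|\sum_ea_e\xi^e\Bigr\|=\sup_e|a_e|\,\eta^{e_1+\dots+e_{36}}
\]
is finite. This norm is ultrametric and submultiplicative. The norm of a matrix is the
maximum of the norms of its entries. Let $\Xi=\sum_{i=1}^4\Xi_i\tau^i$, where the entries
of the $\Xi_i$ are the $\xi_\nu$, numbered in the same way as the $h_\nu$.

\begin{lemma}\label{lem:polydisc}
There is $\hat x\in U(\calb)$ such that $\hat x\equiv x+\Xi$ modulo $\tau^5$, the series
$\sigma(\hat x)^{-1}\hat x$ has degree at most $4$ in $\tau$, and $\hat x$ specializes to
$x$ at $\xi=0$.
\end{lemma}

\begin{proof}
For $S\ge1$ and $\varepsilon>0$ define sets of series over $\calb$ by
\begin{align*}
\calo_S&=\Bigl\{\sum_{i\ge0}X_i\tau^i:\|X_i\|\le S^{[i]}\text{ for all }i\Bigr\},\\
\cali_\varepsilon&=\Bigl\{\sum_{i\ge1}X_i\tau^i:\|X_i\|\le\varepsilon\text{ for all }i\Bigr\}.
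\end{align*}
Then $\calo_S$ is a ring, it contains the inverses of its elements with constant term
$1$, and $\sigma(\calo_S)\subseteq\calo_{S^Q}$. The identity
$T^{Q[i]}\varepsilon^{q^i}=\varepsilon\,(T^Q\varepsilon^{q-1})^{[i]}$ shows that
\begin{equation}\label{eq:absorb}
\calo_{T^Q}\cdot\cali_\varepsilon\subseteq\cali_\varepsilon
\qquad\text{if }\varepsilon\le T^{-\delta}.
\end{equation}
This is where the twisting by $\tau$ is essential.

Put $\tilde x=x+\Xi$. We have $x,\tilde x\in\calo_T$ and $A^0\in\calo_{T^Q}$. Let $A$ be
the part of $\sigma(\tilde x)^{-1}\tilde x$ of degree at most $4$. Since
$x=\sigma(x)A^0$, the difference $Z=A-A^0$ is the part of degree at most $4$ of
\[
\sigma(\tilde x)^{-1}\bigl(\Xi-\sigma(\Xi)A^0\bigr).
\]
Here $\Xi\in\cali_\eta$, and the coefficients of $\sigma(\Xi)A^0$ in degrees at most $4$
have norm at most $\eta^QT^{Q[4]}\le T^{-\delta Q}\le\eta$. By \eqref{eq:absorb} we get
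$Z\in\cali_\eta$.

Now $Z$ has degree at most $4$, and $\rho_t(\gamma^{-1})\in\calo_T$ has degree at most
$2$. So the coefficients of $Z\rho_t(\gamma^{-1})$ have norm at most
$\eta T^{[6]}\le T^{-\delta}$. Apply \eqref{eq:absorb} again, and note that $g^{-1}$ has
coefficients in $\IF$. It follows that
\[
B=\sigma(x)Ax^{-1}=1+\sigma(x)\,Z\rho_t(\gamma^{-1})\,g^{-1}
\]
lies in $\calo_1$. Moreover $B=1$ at $\xi=0$. Hence the products
$\sigma^l(B)\cdots\sigma(B)B$ converge $\xi$-adically to some $y\in\calo_1$, with
$y=\sigma(y)B$ and with $y=1$ at $\xi=0$.

Put $\hat x=yx$. Then $\sigma(\hat x)A=\sigma(y)Bx=\hat x$, which gives the second
assertion, and the third is clear. Finally, modulo $\tau^5$ the element
$\hat x\tilde x^{-1}$ is fixed by $\sigma$ and equals $1$ at $\xi=0$. So it is $1$ modulo
$\tau^5$.
\end{proof}

The point $\hat x\in V_N(\calb)$ defines a homomorphism $\iota\colon R_N\to\calb$. We have
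$\iota(h_\nu)=h_\nu(x)+\xi_\nu$, and the constant term of $\iota(f)$ is $f(x)$. The
element $\Delta=\prod_\nu\iota(h_\nu)$ has norm at most $T^{36\delta}$.

With $\mathbf 1=(1,\dots,1)$, define the Cartier operator on $\calb$ by
\[
\calc\Bigl(\sum_ea_e\xi^e\Bigr)=\sum_e\bigl(a_{Qe+(Q-1)\mathbf 1}\bigr)^{1/Q}\,\xi^e.
\]
It is additive and satisfies
\[
\calc(u^Qv)=u\,\calc(v),\qquad\|\calc(v)\|^Q\le\eta^{-36(Q-1)}\|v\|.
\]
For $e\in\{0,\dots,Q-1\}^{36}$, the value $\calc(\iota(h^e))$ is $1$ if
$e=(Q-1)\mathbf 1$ and is $0$ otherwise. Consequently $\calc(\Delta^{Q-1}\iota(h^e))$ is
$1$ if $e=0$ and is $0$ otherwise. In view of \eqref{eq:basis}, this means that
\[
\iota(\psi f)=\calc\bigl(\Delta^{Q-1}\iota(f)\bigr)\qquad\text{for all }f\in R_N.
\]
Put $M=T^{108\delta}$, so that $\eta^{-36}\|\Delta\|\le M$. We obtain
\[
\frac{\|\iota(\psi f)\|}M\le\Bigl(\frac{\|\iota(f)\|}M\Bigr)^{1/Q}.
\]
If $f\in W_N$, iterating over a period gives $\|\iota(f)\|\le M$. Hence $|f(x)|\le M$,
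that is, $\deg f(x)\le108\,\delta\le Q-3$. Specializing $t$ to $s\in\IF$ completes the
proof of Theorem~\ref{thm:functions}.\qed

\section{A counterexample with trivial intersection}
\label{sec:counterexample}

We keep the notation of Section~\ref{sec:functions} and put $w=Q-1$. Consider the group
\begin{equation}\label{eq:presentation}
\widehat G=\bigl\langle a,\ b,\ c_\lambda\ (\lambda\in\IF^\times)\bigm|
c_\lambda^w=1,\ c_\lambda a=bc_\lambda\ (\lambda\in\IF^\times)\bigr\rangle.
\end{equation}
Let $G$ be the kernel of the homomorphism $\widehat G\to\IZ/w$ that sends $a,b$ to $0$
and every $c_\lambda$ to $1$.

\begin{theorem}\label{thm:example}
The group $G$ is a semidirect product $F_n\rtimes\IZ$ with $n$ finite, and it has a
residual $p$-chain $(G_N)$ with
\[
\lim_{N\to\infty}\frac{b_1(G_N;\IF_p)}{[G:G_N]}\ge Q^{-36}.
\]
\end{theorem}

This implies Theorem~\ref{thm:counterexample}. Indeed, let $(G_i')$ be a cofinal
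$p$-chain. It is residual because $G$ is residually-$p$, and $[G:G_i'F_n]\to\infty$.
Since $d(G_i')\le1+n\,[F_n:F_n\cap G_i']$, we get
\[
\frac{d(G_i')}{[G:G_i']}\le\frac1{[G:G_i']}+\frac n{[G:G_i'F_n]}\longrightarrow0.
\]
Theorem~\ref{thm:Lueck} then gives $b_1^{(2)}(G)=0$.

\subsection{Preliminaries}
We begin with the structure of $G$.

\begin{lemma}\label{lem:fibering}
There is an epimorphism $G\to\IZ$ whose kernel is free of finite rank.
\end{lemma}

\begin{proof}
Number the generators $c_\lambda$ by $j\in\IZ/w$. Pass to the $w$-fold covering of the
presentation complex of \eqref{eq:presentation} and discard repeated $2$-cells. We find
that $G=\pi_1(Y)$, where $Y$ has the following cells, for $i,j\in\IZ/w$:
\begin{itemize}
\item vertices $y_i$, loops $a_i,b_i$ at $y_i$, and edges $c_{j,i}$ from $y_i$ to
$y_{i+1}$;
\item squares expressing $c_{j,i}a_{i+1}=b_ic_{j,i}$;
\item for each $j$, one $w$-gon with boundary $c_{j,0}c_{j,1}\cdots c_{j,w-1}$.
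\end{itemize}
Give the loops height increment $1$. Give $c_{j,i}$ height increment $w-1$ if $i=j$, and
$-1$ otherwise. This defines an epimorphism $G\to\IZ$. Every $2$-cell can be realized as
a convex polygon on which the height is linear and is non-constant on each edge. So the
height is a Morse function on the infinite cyclic covering of $Y$, in the sense of
\cite{BB}. The $j$-th $w$-gon has its bottom at $y_j$ and its top at $y_{j+1}$.

Consider the descending link at $y_i$. It contains one germ of $a_i$ and one germ of
$b_i$. The squares join each descending germ of an incoming edge $c_{j,i-1}$ to the germ
of $a_i$, and each descending germ of an outgoing edge $c_{j,i}$ to the germ of $b_i$, in
both cases by exactly one edge. This gives two disjoint stars. Exactly one $w$-gon has
its top at $y_i$, and it joins an incoming germ to an outgoing one. So the descending
link is a tree. The same argument applies to the ascending link.

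By the Morse lemma of Bestvina and Brady \cite[Lemma~2.5]{BB}, the infinite cyclic
covering is homotopy equivalent to a level set, which is a finite graph.
\end{proof}

Let $\Lambda$ be the free product of the cyclic groups $C_\lambda=\langle c_\lambda\rangle$
of order $w$, and let $J\le\Lambda$ be generated by all $c_\lambda^{-1}c_\mu$. Eliminating
$b$ from \eqref{eq:presentation} gives
\begin{equation}\label{eq:semidirect}
\widehat G=\Lambda*_J(J\times\langle a\rangle)=F(\Lambda/J)\rtimes\Lambda,
\end{equation}
where $\Lambda$ permutes the basis of the free group $F(\Lambda/J)$, and $a$ is the basis
element $J$.

Let $E=U(\IF)\rtimes\IF^\times$, with product $(g,s)(g',s')=(g\rho_s(g'),ss')$. It acts on
series $v=\sum v_i\tau^i$ with $v_i\in\IF^3$ by $(g,s)v=g\rho_s(v)$, where $\rho_s$ is
given by the same formula as before. We shall embed $\Lambda$ in $E$ so that $J$ becomes
the stabilizer of a vector.

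For $\lambda\in\IF^\times$ put $u_\lambda=\lambda e_1+e_2$ and
\[
B_\lambda=\begin{pmatrix}\lambda&-\lambda^{q+1}&1\\1&-\lambda^q&0\\0&0&0\end{pmatrix},
\qquad\beta_\lambda=B_\lambda\tau.
\]
Then $B_\lambda e_3=e_1$, $B_\lambda e_1=u_\lambda$ and
$B_\lambda u_\mu^{(q)}=(\mu^q-\lambda^q)u_\lambda$. Hence $\beta_\lambda^2$ kills $e_1$
and $e_2$ and sends $e_3$ to $u_\lambda\tau^2$, and $\beta_\lambda^3=0$. Fix a generator
$\zeta$ of $\IF^\times$ and put
\[
\kappa=\frac1{\zeta-1},\qquad\kappa'=\frac\kappa{\zeta^{1+q}-1},\qquad
\gamma_\lambda=1+\kappa\beta_\lambda+\kappa'\beta_\lambda^2.
\]
Since $\beta_\lambda^3=0$, the element $\gamma_\lambda$ is short. Conjugating $(1,s)$ by
$\gamma_\lambda$ gives
\[
c_\lambda(s)=\bigl(\gamma_\lambda^{-1}\rho_s(\gamma_\lambda),s\bigr)
=\bigl(1+\alpha_1(s)\beta_\lambda+\alpha_2(s)\beta_\lambda^2,\ s\bigr),
\]
where
\[
\alpha_1(s)=\kappa(s-1),\qquad\alpha_2(s)=\kappa'(s^{1+q}-1)-\kappa^{1+q}(s-1)^q.
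\]
Map $\Lambda$ to $E$ by $c_\lambda\mapsto c_\lambda(\zeta)=(1+\beta_\lambda,\zeta)$. The
image of $C_\lambda$ consists of the $c_\lambda(s)$ with $s\in\IF^\times$.

\begin{lemma}\label{lem:pingpong}
The homomorphism $\Lambda\to E$ is injective, and the stabilizer of $e_3$ in $\Lambda$ is
$J$.
\end{lemma}

\begin{proof}
We first check that $\alpha_2(s)\ne0$ for $s\ne1,\zeta$. For $s\ne1$ put $y=1/(s-1)$.
Then $(s^{1+q}-1)/(s-1)^q=1+(y^q+1)/y$. So $\alpha_2(s)=0$ means that
$(y^q+1)/y=\theta$, where
\[
\theta=(\kappa^q+1)/\kappa=\zeta\,(\kappa\zeta)^{q-1}.
\]
In that case $(y-\kappa)^q=\theta\,(y-\kappa)$. Since $\zeta$ generates $\IF^\times$, the
element $\theta$ is not a $(q-1)$-th power in $\IF$. Hence $y=\kappa$, that is, $s=\zeta$.

Let $v'$ be a polynomial in $\tau$ with coefficients in $\IF e_1+\IF e_2$. Then
\[
c_\lambda(s)(e_3+v')=e_3+\alpha_1(s)e_1\tau+\alpha_2(s)u_\lambda\tau^2
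+(1+\alpha_1(s)\beta_\lambda)\rho_s(v').
\]
Let $S_\lambda$ be the set of vectors $e_3+v'$ for which $v'$ has degree at least $2$ and
leading coefficient in $\IF^\times u_\lambda$. These sets are non-empty and disjoint, and
none contains $e_3$. The formula shows that
\begin{itemize}
\item[(i)] $cS_\mu\subseteq S_\lambda$ if $1\ne c\in C_\lambda$ and $\mu\ne\lambda$;
\item[(ii)] $ce_3\in S_\lambda$ if $c\in C_\lambda\setminus\{1,c_\lambda\}$;
\item[(iii)] $c_\lambda e_3=e_3+e_1\tau$ for every $\lambda$.
\end{itemize}
Injectivity follows from (i) by the ping-pong lemma, and $J$ fixes $e_3$ by (iii).

Conversely, let $g=g_m\cdots g_1$ be a reduced word in the free product, with $m\ge1$,
that fixes $e_3$. By (i) and (ii) we must have $g_1=c_\lambda$ for some $\lambda$, and by
(iii) we have $m\ge2$. Let $g_2\in C_\mu$. Then
$gc_\lambda^{-1}c_\mu=g_m\cdots g_3(g_2c_\mu)$ is shorter than $g$ and fixes $e_3$. By
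induction on $m$ we conclude that $g\in J$.
\end{proof}

Let $E_N=U_N(\IF)\rtimes\IF^\times$, and let $\Lambda_N$ be the image of $\Lambda$ in
$E_N$. For a finite group $L$ with a homomorphism $\Lambda\to L$, put
\[
\calk(L)=\Bigl\{\varphi\colon L\to\IF\ :\ \sum_{c\in C_\lambda}\varphi(xc)=0
\text{ for all }x\in L,\ \lambda\in\IF^\times\Bigr\}.
\]
The conditions split over the left cosets of the image of $\Lambda$. So
$\dim\calk(L)/|L|$ depends only on the kernel of $\Lambda\to L$.

\begin{lemma}\label{lem:code}
For $N\ge4$ we have $\dim\calk(E_N)/|E_N|\ge Q^{-36}/w$.
\end{lemma}

\begin{proof}
For $f\in W_N$ define $\varphi(g,s)=sf(g)$. Given $x=(g,s_0)$, put
$g'=g\rho_{s_0}(\gamma_\lambda^{-1})$. Then
$xc_\lambda(s)=(g'\rho_{s_0s}(\gamma_\lambda),s_0s)$, and therefore
\[
\sum_{c\in C_\lambda}\varphi(xc)=\sum_{s\in\IF^\times}s\,f\bigl(g'\rho_s(\gamma_\lambda)\bigr).
\]
By Theorem~\ref{thm:functions} the summand is a linear combination of
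$s,s^2,\dots,s^{Q-2}$, and each of these powers sums to zero over $\IF^\times$. So $W_N$
embeds in $\calk(E_N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
The first assertion is Lemma~\ref{lem:fibering}. We now define the chain.

By Lemma~\ref{lem:pingpong} we can identify $\Lambda/J$ with the orbit
$\Omega=\Lambda e_3$. Let $\Omega_N$ be its reduction modulo $\tau^{N+1}$, a finite set on
which $\Lambda_N$ acts. Let $\Pi_N=F(\Omega_N)/D_N(F(\Omega_N))$, where $D_N$ is the
derived $p$-series as in Section~\ref{sec:equality}. This is a finite $p$-group. By
\eqref{eq:semidirect} there is an epimorphism
\[
\widehat G=F(\Omega)\rtimes\Lambda\longrightarrow L_N=\Pi_N\rtimes\Lambda_N.
\]
Let $G_N$ be its kernel. These subgroups are nested and $G_0=G$. The quotient $G/G_N$ is
an extension of a subgroup of $U_N(\IF)$ by $\Pi_N$, so $(G_N)$ is a $p$-chain in $G$.

The chain is residual. An element outside $F(\Omega)$ survives in some $\Lambda_N$ by
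Lemma~\ref{lem:pingpong}. An element $1\ne f\in F(\Omega)$ lies in $F(\Omega')$ for some
finite $\Omega'\subset\Omega$. For large $N$ the set $\Omega'$ injects into $\Omega_N$, so
that $F(\Omega')$ is a retract of $F(\Omega_N)$. Also $f\notin D_N(F(\Omega'))$ for large
$N$, because free groups are residually-$p$. Hence $f$ survives in $\Pi_N$.

It remains to estimate the homology. Let $N\ge4$, and let $V$ be the space of functions
$L_N\to\IF$, with the action $(g\varphi)(x)=\varphi(xg)$. Shapiro's lemma gives
$b_1(G_N;\IF_p)=\dim_\IF H^1(\widehat G;V)$. For $\varphi\in\calk(L_N)$ put
\[
z(c_\lambda)=\varphi,\qquad z(a)=0,\qquad z(b)=\varphi-b\varphi.
\]
These values respect the relations \eqref{eq:presentation}, since
\[
z(c_\lambda^w)=\sum_{c\in C_\lambda}c\varphi=0,\qquad
z(c_\lambda a)=\varphi=z(bc_\lambda).
\]
So $\calk(L_N)$ embeds in the space of cocycles $\widehat G\to V$. If such a cocycle is
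the coboundary of $v\in V$, then $av=v$. The image of $a$ in $\Pi_N$ has order at least
$p^N$, as one sees by mapping $F(\Omega_N)$ to $\IZ$. So the vectors fixed by $a$ form a
space of dimension at most $p^{-N}|L_N|$.

The maps from $\Lambda$ to $L_N$ and to $E_N$ have the same kernel. Thus
Lemma~\ref{lem:code} gives
\[
b_1(G_N;\IF_p)\ge\dim\calk(L_N)-p^{-N}|L_N|\ge\Bigl(\frac{Q^{-36}}w-p^{-N}\Bigr)|L_N|.
\]
Since $|L_N|=w\,[G:G_N]$, we conclude that
\[
\frac{b_1(G_N;\IF_p)}{[G:G_N]}\ge Q^{-36}-wp^{-N}.
\]
The left side converges by Theorem~\ref{thm:EL}, and letting $N\to\infty$ proves
Theorem~\ref{thm:example}.\qed

\end{document}
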